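\documentclass[reqno,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notational Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cs}{\mathbb{C}_\infty}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
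\numberwithin{equation}{section}

\title{Asymptotic Sufficiency of Linear Spectral Statistics\\
for Deformed Gaussian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider real or complex Gaussian matrices deformed by a matrix $V$ of full
rank, which enters either as a summand or as a population covariance. Under
local alternatives for $V$, we prove that the log-likelihood ratio of the entire
spectrum is asymptotically a linear spectral statistic, and we express its
Gaussian limit through a Dirichlet energy. The limiting spectrum may have
several components and cusps. It follows that tests based on linear spectral
statistics are asymptotically optimal and that subcritical spikes cannot be
detected consistently. We also prove that the minimax rate for estimating the
spectral distribution of $V$ is $1/\log N$.
\end{abstract}

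\section{Introduction}

In classical statistics, the central limit theorem has a companion. For
independent samples, the log-likelihood ratio of two nearby hypotheses is itself
asymptotically a sum of independent terms, so that nothing is lost by looking
only at such sums. This is Le Cam's local asymptotic normality \cite{vdV}. For a
random matrix $W$ with eigenvalues $\lambda_1\le\dots\le\lambda_N$, the sums in
question are the linear spectral statistics (LSS)
\begin{equation}
\Tr f(W)=\sum_{i=1}^N f(\lambda_i).
\end{equation}

Gaussian fluctuations of LSS are known for Wigner matrices \cite{BY,LP} and for
sample covariance matrices \cite{BS,NY}. For the sum of a Wigner matrix and a
diagonal matrix $V$, whose limiting spectrum was found by Pastur \cite{Pastur},
the central limit theorem was proved by Ji and Lee \cite{JL}. Later work treated
general deformations \cite{DF}, mesoscopic scales \cite{LSX} and, for Wigner
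matrices, test functions of almost optimal regularity \cite{LS}. Each of these
theorems yields tests of hypotheses on the matrix, but none says whether a
better test exists. The spectrum has $N$ strongly correlated degrees of freedom,
and much of it, such as the gaps and the extreme eigenvalues, is invisible to
smooth LSS.

The question has been answered when the null hypothesis is isotropic. For a
perturbation of finite rank, Onatski, Moreira and Hallin \cite{OMH} and Johnstone
and Onatski \cite{JO} showed that the log-likelihood ratio is asymptotically an
LSS. Related results on spiked models are in \cite{BM,ChanLee,ChungLee,EKJ}.
For a general $V$, the likelihood ratio is a quotient of two
Harish-Chandra--Itzykson--Zuber integrals of full rank. Their logarithms are of
order $N^2$ and are known in general only to leading order \cite{GZ}, whereas
the quotient is decided at order one. Dobriban \cite{Dob} found the most
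powerful LSS for a spike added to a general population covariance. To our
knowledge, it was not known whether this test is optimal among all tests, or
even whether a subcritical spike can be detected consistently by other means.
The situation for estimation is similar. Estimators of the spectrum of $V$ were
constructed in \cite{ElK,KV,Maida}, with a logarithmic rate in \cite{KV}, but we
are not aware of a matching lower bound.

In this paper we answer these questions for Gaussian noise, both for deformed
Wigner matrices and for sample covariance matrices. Let $\Omega$ be the range of
the subordination function of the limiting spectrum. Given two deformations $V$
and $\wt V$, consider the function
$h(w)=\log\det(w-\wt V)-\log\det(w-V)$ near $\overline\Omega$. We prove the
following.
\begin{itemize}
\item If $h$ converges, the log-likelihood ratio of the two spectra is
asymptotically an LSS. Its variance is a fixed multiple of the least Dirichlet
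energy of an extension of $\im h$ from $\Omega$ to the upper half-plane.
\item The spectral distribution of $V$ can be estimated in Wasserstein distance
with an error of order $1/\log N$, and no estimator does better.
\end{itemize}
The first statement does not require the eigenvalues of $V$ and $\wt V$ to be
close to each other at a polynomial rate. This is what makes it applicable to
the second.

We do not evaluate any spherical integral. Instead we remove a small fraction of
the noise and restore it by Dyson Brownian motion. The main step shows that this
flow forgets, in total variation, everything about its initial condition except
the asymptotic law of the LSS. The spectrum is therefore at most as informative
as the LSS of a slightly less noisy matrix, and at least as informative as its
own LSS. The two bounds meet as the fraction tends to zero.

The main step uses the coupling of two Dyson Brownian motions introduced in
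\cite{BEYY} and the method of characteristics of \cite{HL,Bourgade}. See
\cite{LX} for a recent homogenization result for this coupling. The difficulty
is that total variation requires the root mean square distance between the
coupled eigenvalues to be $o(1/N)$, including at the edges. We obtain this from
a Nash-type inequality on a logarithmic scale, so that no local law on small
scales is needed. The link between LSS and the Gaussian free field goes back to
\cite{Borodin}. The use of polynomial approximation and moment matching for
minimax bounds follows \cite{CaiLow,KV}.

Section~\ref{sec:results} contains the definitions and the results. In
Section~\ref{sec:strategy} we deduce the main theorem from two propositions and
collect preliminary lemmas. Section~\ref{sec:coupling} proves the coupling
proposition, and Section~\ref{sec:minimax} proves the minimax theorem.
Appendix~\ref{app:gauss} analyzes the limiting Gaussian laws, and
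Appendix~\ref{app:lemmas} proves the preliminary lemmas.

\begin{notation}
The letters $c$ and $C$ denote positive constants independent of $N$, whose
values may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$. The
upper half-plane is $\C^+$, the Riemann sphere is $\Cs$, and $\Phi$ is the
standard normal distribution function. The Stieltjes transform of $\mu$ is
$m_\mu(w)=\int(v-w)^{-1}\mu(\dd v)$.
\end{notation}

\section{Definitions, Assumptions and Main Results}\label{sec:results}

\subsection{Definitions}

\begin{definition}
Let $V=V_N$ be a deterministic $N\times N$ matrix, real symmetric if $\beta=1$
and Hermitian if $\beta=2$, with eigenvalues $v_1,\dots,v_N$ and empirical
spectral distribution $\wh\nu_N$. We consider two models.
\begin{enumerate}[(A)]
\item \emph{Deformed Wigner matrix:} $W=V+G$, where $G$ is the GOE or GUE matrix
with density proportional to $\exp(-\beta N\Tr G^2/4)$.
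\item \emph{Sample covariance matrix:} $W=n^{-1}V^{1/2}XX^*V^{1/2}$, where $V>0$
and $X$ is an $N\times n$ matrix of independent standard real or complex
Gaussian variables. We assume $\gamma_N:=N/n\to\gamma\in(0,\infty)\setminus\{1\}$.
\end{enumerate}
We denote by $P_N$ the law of the spectrum of $W$. It depends only on the
eigenvalues of $V$. A second deformation is denoted by $\wt V$, and the
associated objects by $\wt v_i$, $\wt W$ and $\wt P_N$.
\end{definition}

\begin{definition}
For a compactly supported probability measure $\nu$ and $w\in\C$, let
\begin{equation}
Q(w):=\int\frac{\nu(\dd v)}{|w-v|^2}\quad\text{in Model A},\qquad
Q(w):=\gamma\int\frac{v^2\,\nu(\dd v)}{|w-v|^2}\quad\text{in Model B},
\end{equation}
with values in $(0,\infty]$. We set $\Omega:=\{w\in\C^+:Q(w)<1\}$.
\end{definition}

\begin{assumption}\label{ass}
The sequences $V_N$ and $\wt V_N$ satisfy the following.
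\begin{enumerate}[(i)]
\item $\wh\nu_N$ converges weakly to $\nu$.
\item There is a finite union $I$ of disjoint compact intervals, contained in
$(0,\infty)$ in Model B, such that $Q>1$ on $I$. For all $i$ and $N$, the numbers
$v_i$ and $\wt v_i$ lie in the same interval of $I$.
\item There is a compact set $K$ with $I\subset K\subset\{Q>1\}$ such that
\begin{equation}
h_N(w):=\sum_{i=1}^N\log\frac{w-\wt v_i}{w-v_i}
\end{equation}
converges locally uniformly on $\Cs\setminus K$. We denote the limit by $h$.
\end{enumerate}
\end{assumption}

\begin{remark}
For a single interval $I$, condition (ii) corresponds to the regularity
assumption of \cite{JL}. In general, the limiting spectrum may have several
components and cusps. Condition (iii) holds if $\wt V$ is obtained by moving
finitely many eigenvalues of $V$ between fixed locations, and also if
$\wt v_i=v_i+g(v_i)/N$ with $g$ continuous. Section~\ref{sec:minimax} gives an
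example with $h=0$ in which $|\wt v_i-v_i|$ is typically of order $1/\log N$.
\end{remark}

\begin{definition}
Let $H_0^1(\C^+)$ be the completion of $C_c^\infty(\C^+)$ in the Dirichlet norm.
We define $\sd\ge0$ by
\begin{equation}\label{eq:d}
\sd^2:=\frac{\beta}{2\pi}\min\Big\{\int_{\C^+}|\nabla U|^2:\
U\in H_0^1(\C^+),\ U=\im h\text{ on }\Omega\Big\}.
\end{equation}
\end{definition}

\subsection{Statement of the result}

The laws $P_N$ and $\wt P_N$ have positive densities with respect to the same
measure. We write $\mathcal L_N:=\dd\wt P_N/\dd P_N$.

\begin{theorem}\label{thm:main}
Consider Model A or Model B under Assumption~\ref{ass}. Then $\sd<\infty$, and
there are real polynomials $f_k$ and constants $c_{N,k}$ such that, for every
$\epsilon>0$,
\begin{equation}\label{eq:lan}
\lim_{k\to\infty}\limsup_{N\to\infty}
P_N\Big[\big|\log\mathcal L_N-\Tr f_k(W)+c_{N,k}\big|>\epsilon\Big]=0.
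\end{equation}
Under $P_N$, the random variable $\log\mathcal L_N$ converges in distribution to
the Gaussian law with mean $-\sd^2/2$ and variance $\sd^2$.
\end{theorem}

\begin{corollary}\label{cor:test}
Under the same assumptions, $P_N$ and $\wt P_N$ are mutually contiguous and
\begin{equation}
\TV(P_N,\wt P_N)\longrightarrow2\Phi(\sd/2)-1.
\end{equation}
The power of the best test of level $\alpha$ converges to
$\Phi(\sd+\Phi^{-1}(\alpha))$, and tests based on one LSS come arbitrarily close
to this limit. If the eigenvectors of the deformation are unknown, no test that
uses the whole matrix (in Model B, the data $V^{1/2}X$) does better in the
minimax sense.
\end{corollary}

\begin{remark}
A spike $\theta$ with $Q(\theta)<1$ produces an outlier \cite{BaikS,BBP,CDFF}.
Suppose instead that one eigenvalue of $V$ is moved to $\theta$ within a
component of $\{Q>1\}\cap\R$. Then Corollary~\ref{cor:test} shows that no test
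detects this with vanishing error. Thus the Baik--Ben Arous--P\'ech\'e threshold
is also the threshold of consistent detection on a background of full rank.

In Model A with $\nu=\delta_0$, the domain $\Omega$ is the exterior of the unit
half-disc, and moving one eigenvalue from $0$ to $\theta$ gives
$\sd^2=-\frac\beta2\log(1-\theta^2)$. In Model B with $\nu=\delta_1$, moving one
eigenvalue from $1$ to $1+\theta$ gives
$\sd^2=-\frac\beta2\log(1-\theta^2/\gamma)$. These are the values known from
\cite{JO,OMH}.
\end{remark}

\begin{remark}
In Model A, with $\Lambda$ the diagonal matrix of the eigenvalues of $W$,
\[
\mathcal L_N=e^{-\beta N(\Tr\wt V^2-\Tr V^2)/4}\,
\frac{\int e^{\beta N\Tr(\Lambda U\wt VU^*)/2}\,\dd U}
{\int e^{\beta N\Tr(\Lambda UVU^*)/2}\,\dd U}.
\]
Hence Theorem~\ref{thm:main} describes a quotient of spherical integrals of full
rank up to a factor $1+o(1)$, for typical $\Lambda$ and with no smallness
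condition on $V$.
\end{remark}

Our second theorem concerns estimation and does not need Assumption~\ref{ass}.
Let $\mathcal W_1$ denote the Wasserstein distance of order one.

\begin{theorem}\label{thm:minimax}
Let $I$ be a compact interval of positive length, contained in $(0,\infty)$ in
Model B. For all sufficiently large $N$,
\begin{equation}
\frac{c}{\log N}\le\inf_{\mu}\sup_{V}\E\,\mathcal W_1(\mu,\wh\nu_N)
\le\frac{C}{\log N}.
\end{equation}
The supremum is over all $V$ with spectrum in $I$. The infimum is over all
estimators $\mu$ based on $W$ in Model A, and on the data $V^{1/2}X$ in Model B.
\end{theorem}

\begin{remark}
We do not treat non-Gaussian noise, the ratio $\gamma=1$, or spikes with
$Q(\theta)\le1$. Theorem~\ref{thm:main} also leaves out the borderline
alternatives for which $h_N$ is bounded on $\Omega$ but on no neighborhood of
$\overline\Omega$.
\end{remark}

\section{Strategy of the Proof}\label{sec:strategy}

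\subsection{Removing a part of the noise}

For $t\le0$ close to zero, let $W_t:=V+\sqrt{1+t}\,G$ in Model A. In Model B, let
$W_t$ be the sample covariance matrix with population covariance $V+t$. We pass
from one time to a later one by adding independent Gaussian noise to the matrix
in Model A, and to the data in Model B. By the invariance of the noise, the
spectrum of $W_t$ is a Markov process whose transition kernel does not depend on
$V$. For $t_0<0$, we denote the kernel from time $t_0$ to time $0$ by
$\mathsf K$.

The limiting spectrum of $W_t$ is described by
\begin{equation}\label{eq:Z}
Z_t(w):=\begin{cases}
w-(1+t)m_\nu(w)&\text{(A)},\\
(1-\gamma)(w+t)-\gamma(w+t)^2m_\nu(w)&\text{(B)}.
\end{cases}
\end{equation}
In both cases $Z_t(w)=w+c_t+\int(w-v)^{-1}\sigma_t(\dd v)$ with $c_t\in\R$, where
$\sigma_t=(1+t)\nu$ in Model A and $\sigma_t(\dd v)=\gamma(v+t)^2\nu(\dd v)$ in
Model B. Let
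\[
Q_t(w):=\int\frac{\sigma_t(\dd v)}{|w-v|^2},\qquad
\Omega_t:=\{w\in\C^+:Q_t(w)<1\}.
\]
Then $Q_0=Q$, the function $Q_t$ increases with $t$, and
\begin{equation}\label{eq:imZ}
\im Z_t(w)=(1-Q_t(w))\im w,\qquad|1-Z_t'(w)|\le Q_t(w).
\end{equation}
We use the following facts from \cite{Biane,SC}. The map $Z_t$ is conformal from
$\Omega_t$ onto $\C^+$ and extends to a homeomorphism of the closures. With
$\omega_t$ its inverse, the limiting spectral distribution $\rho_t$ of $W_t$ has
the Stieltjes transform $m_t$ given by
\begin{equation}\label{eq:m}
m_t(z)=\frac{\omega_t(z)-z}{1+t}\quad\text{(A)},\qquad
\gamma m_t(z)=\frac{1-\gamma}{z}-\frac1{\omega_t(z)+t}\quad\text{(B)}.
\end{equation}
The measure $\rho_t$ has a density, apart from an atom at $0$ in Model B with
$\gamma>1$. The support $S_t$ of this density is the closure of
$Z_t(\partial\Omega_t\cap\C^+)$, and $Z_t$ maps $\{Q_t<1\}$ into
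$\C\setminus S_t$. In Model B, the set $S_t$ is bounded away from $0$.

\begin{notation}
A hat, as in $\wh Z_t,\wh Q_t,\wh\omega_t,\wh m_t,\wh\rho_t,\wh S_t$, means that
$(\nu,\gamma)$ is replaced by $(\wh\nu_N,\gamma_N)$. A check means the same for
the empirical spectral distribution $\check\nu_N$ of $\wt V$. We write
$s_t(z):=N^{-1}\Tr(W_t-z)^{-1}$. The \emph{moving} eigenvalues are all the
eigenvalues in Model A, and the $\min(N,n)$ nonzero ones in Model B.
\end{notation}

We collect the polynomial LSS in the sequence
\begin{equation}
\xi_{N,t}:=\Big(\sum_{i=1}^N\lambda_i^k-N\int x^k\,\wh\rho_t(\dd x)\Big)_{k\ge1}
\in\R^{\mathbb N},
\end{equation}
with the same centering for $W_t$ and for $\wt W_t$. Let $\sd_t$ be defined by
\eqref{eq:d} with $\Omega_t$ in place of $\Omega$. We fix $t_*<0$ as in
Lemma~\ref{lem:det} below.

\begin{proposition}\label{prop:gauss}
Let $t\in[t_*,0]$. For $W_t$, the sequence $\xi_{N,t}$ converges weakly to a
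Gaussian law $\mathcal G_t$. For $\wt W_t$, it converges weakly to a translate
$\wt{\mathcal G}_t$ of $\mathcal G_t$. The Cameron--Martin norm of the translation
is $\sd_t<\infty$, and $\limsup_{t\uparrow0}\sd_t\le\sd$.
\end{proposition}

\begin{proposition}\label{prop:coupling}
Fix $t_0\in[t_*,0)$. Let $\mu_N$ be absolutely continuous and contiguous with
respect to the law of the spectrum of $W_{t_0}$, and let $\wt\mu_N$ be so with
respect to that of $\wt W_{t_0}$. If $\xi_{N,t_0}$ has the same weak limit under
$\mu_N$ and under $\wt\mu_N$, then
\[
\TV(\mu_N\mathsf K,\wt\mu_N\mathsf K)\longrightarrow0.
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $t_0\in[t_*,0)$. By Proposition~\ref{prop:gauss} and Skorokhod's theorem, we
can construct the spectrum of $W_{t_0}$ together with a sequence $\xi$ of law
$\mathcal G_{t_0}$, so that $\xi_{N,t_0}-\xi\to0$ in probability in each
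coordinate. We then run the Markov process up to time $0$ with independent
noise. Let
\[
\ell:=\frac{\dd\wt{\mathcal G}_{t_0}}{\dd\mathcal G_{t_0}}(\xi),\qquad
R_N:=\E[\,\ell\mid\text{spectrum at time }0\,].
\]
The Cameron--Martin formula and Jensen's inequality give
$\E R_N^2\le\E\ell^2=\exp(\sd_{t_0}^2)$.

Let $\mu_N$ be the law of the spectrum at time $t_0$ under the measure weighted
by $\ell$. Its density is bounded in $L^2$, so it is contiguous to the original
law. Under $\mu_N$, the sequence $\xi_{N,t_0}$ converges to
$\wt{\mathcal G}_{t_0}$. We apply Proposition~\ref{prop:coupling}, with $\wt\mu_N$
the law of the spectrum of $\wt W_{t_0}$. Since $\mu_N\mathsf K=R_NP_N$ and
$\wt\mu_N\mathsf K=\wt P_N$, we obtain
\begin{equation}\label{eq:RL}
\E|R_N-\mathcal L_N|\longrightarrow0.
\end{equation}

Now let $f$ be a real polynomial. By Proposition~\ref{prop:gauss} at $t=0$, we can
multiply $f$ by a constant and center it so that $X_N=\Tr f-\mathrm{const}_N$
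converges to $\mathcal N(0,d_f^2)$ under $P_N$ and to $\mathcal N(d_f^2,d_f^2)$
under $\wt P_N$. Here $d_f$ is the limiting mean shift divided by the standard
deviation, and $\sup_fd_f=\sd$. Set $g(x)=e^{x-d_f^2/2}$ and $g_A=\min(g,A)$, and
let $X$ have law $\mathcal N(0,d_f^2)$. By \eqref{eq:RL},
\[
\E[R_Ng_A(X_N)]=\int g_A(X_N)\,\dd\wt P_N+o(1)\longrightarrow\E[g(X)g_A(X)].
\]
Expanding the square, we find
\[
\limsup_{N\to\infty}\E\big(R_N-g_A(X_N)\big)^2
\le e^{\sd_{t_0}^2}-2\E[g(X)g_A(X)]+\E g_A(X)^2 .
\]
As $A\to\infty$, the right-hand side tends to $e^{\sd_{t_0}^2}-e^{d_f^2}$. We use
\eqref{eq:RL} once more and then let $t_0\uparrow0$. This gives
\begin{equation}
\limsup_{A\to\infty}\limsup_{N\to\infty}\E|\mathcal L_N-g_A(X_N)|
\le\big(e^{\sd^2}-e^{d_f^2}\big)^{1/2}.
\end{equation}
Choose $f_k$ with $d_{f_k}\to\sd$. The limit laws of $X_N$ are tight in $k$, so we
may remove the truncation and take logarithms. This proves \eqref{eq:lan}, and
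with it the Gaussian limit of $\log\mathcal L_N$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:test}]
We have $\TV(P_N,\wt P_N)=\E(1-\mathcal L_N)_+$, which gives the limit.
Contiguity and the power follow from Le Cam's lemmas and the Neyman--Pearson
lemma \cite{vdV}. The test based on $f$ has limiting power
$\Phi(d_f+\Phi^{-1}(\alpha))$. For the last claim, conjugate $V$ and $\wt V$ by a
Haar distributed matrix. Given the spectrum, the observation is then uniformly
distributed on its orbit under both hypotheses. Thus the spectrum is a
sufficient statistic for these two mixtures.
\end{proof}

\subsection{Preliminary results}

The next two lemmas are proved in Appendix~\ref{app:lemmas}. In them, $z$ ranges
over a fixed bounded subset of $\C^+$, and $\psi$ is supported in a fixed compact
interval.

\begin{lemma}\label{lem:det}
There are $t_*<0$ and $\epsilon>0$ such that the following hold for large $N$ and
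$t\in[t_*,0]$.
\begin{enumerate}[(i)]
\item We have $Q_t\ge1+\epsilon$ on the $\epsilon$-neighborhood of $K$. The same
holds with $(\nu,\gamma)$ replaced by
$((1-\alpha)\wh\nu_N+\alpha\check\nu_N,\gamma_N)$, for every $\alpha\in[0,1]$.
\item We have $|\check m_t(z)-\wh m_t(z)|\le C/(N\im z)$. Moreover, uniformly for
large $|\zeta|$,
\begin{equation}\label{eq:shift}
N\int\log(1-x/\zeta)\,(\check\rho_t-\wh\rho_t)(\dd x)
\longrightarrow h(\omega_t(\zeta)).
\end{equation}
\item Fix $t_0\in[t_*,0)$. Uniformly for $t\in[t_0,t_0/4]$, the set $S_t$ is a
finite union of intervals whose lengths and gaps are at least $c$. The set
$\wh S_t$ has the same number of components, and its endpoints converge to those
of $S_t$. The endpoints of $\check S_t$ are within $C/N$ of those of $\wh S_t$. If
$\kappa(E)$ is the distance from $E$ to the nearest endpoint of $\wh S_t$, then
\begin{equation}\label{eq:sqrt}
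\wh\rho_t(E)\ge c\sqrt{\kappa(E)},\qquad E\in\wh S_t.
\end{equation}
\end{enumerate}
\end{lemma}

We call a spectrum \emph{regular at time $t$} if its moving eigenvalues lie within
$N^{-1/5}$ of $\wh S_t$ and its empirical distribution is within L\'evy distance
$CN^{-1/20}$ of $\wh\rho_t$.

\begin{lemma}\label{lem:prob}
For $t\in[t_*,0]$, the following hold for $W_t$, and also for $\wt W_t$ with the
same $\wh m_t$ and $\wh\rho_t$.
\begin{enumerate}[(i)]
\item $\E|s_t(z)-\wh m_t(z)|^4\le CN^{-4}(\im z)^{-24}$.
\item $\E|\Tr\psi(W_t)-N\int\psi\,\dd\wh\rho_t|^2\le C\|\psi\|_{C^8}^2$.
\item Fix $t_0\in[t_*,0)$. Uniformly for $t\in[t_0,t_0/4]$, the spectrum is regular
at time $t$ with probability $1-o(1)$.
\end{enumerate}
For $W_0$, the bound (i) holds without Assumption~\ref{ass}, uniformly over all $V$
with spectrum in a fixed compact set, contained in $(0,\infty)$ in Model B.
\end{lemma}

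The last input is the known central limit theorem. In Model A it is due to
\cite{JL} in the one-cut case and to \cite{DF} in general. In Model B it is due
to \cite{BS}. These papers state the mixed second derivative of \eqref{eq:cov}.

\begin{lemma}\label{lem:clt}
Suppose that $\wh\nu_N\to\nu$ and that the norms of $V_N$ are bounded. Then for
$W_t$ the sequence $\xi_{N,t}$ converges weakly to a Gaussian sequence
$(\xi_k)_{k\ge1}$, whose law depends only on $\nu,\beta,\gamma$ and $t$. For large
$|z|$, the series $\Xi(z)=-\sum_k\xi_k/(kz^k)$ has the bilinear covariance
\begin{equation}\label{eq:cov}
\Cov(\Xi(z_1),\Xi(z_2))
=-\frac2\beta\log\frac{z_1-z_2}{\omega_t(z_1)-\omega_t(z_2)}.
\end{equation}
\end{lemma}

\section{Proof of Proposition~\ref{prop:coupling}}\label{sec:coupling}

In this section $t_0$ is fixed, and constants may depend on it. Indices run over
the moving eigenvalues, in increasing order.

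\subsection{The coupled dynamics}

Let $x_i=\lambda_i$ in Model A and $x_i=\sqrt{\lambda_i}$ in Model B. With
independent standard Brownian motions $B_i$ and $a=|n-N|+1-1/\beta$, the Markov
process is given by
\begin{align}
\dd x_i&=\sqrt{\frac2{\beta N}}\,\dd B_i
+\frac1N\sum_{j\ne i}\frac{\dd t}{x_i-x_j}&&\text{(A)},\label{eq:sdeA}\\
\dd x_i&=\frac{\dd B_i}{\sqrt{\beta n}}+\frac1{2n}\Big[\sum_{j\ne i}
\Big(\frac1{x_i-x_j}+\frac1{x_i+x_j}\Big)+\frac a{x_i}\Big]\dd t&&\text{(B)}.
\label{eq:sdeB}
\end{align}
These equations have unique strong solutions without collisions \cite{AGZ,Bru,GM}.

Let $x(t_0)$ and $\wt x(t_0)$ have the laws $\mu_N$ and $\wt\mu_N$. By Skorokhod's
theorem, we can couple them so that
\begin{equation}\label{eq:moments}
\sum_i\lambda_i(t_0)^k-\sum_i\wt\lambda_i(t_0)^k\longrightarrow0
\quad\text{in probability, for every }k.
\end{equation}
We drive both processes by the same Brownian motions, independent of the initial
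data. We refer to the laws of the spectra of $(W_t)$ and $(\wt W_t)$ as the
\emph{reference laws}. By contiguity, an event that concerns only one of the two
processes has probability tending to one whenever this is so under its reference
law.

The difference $u=x-\wt x$ solves an ordinary differential equation. In Model A,
\[
\dot u_i=-\frac1N\sum_{j\ne i}\frac{u_i-u_j}{(x_i-x_j)(\wt x_i-\wt x_j)}.
\]
In Model B, the factor $1/N$ is replaced by $1/(2n)$, and there are additional
terms, which are negative multiples of $u_i+u_j$ and of $u_i$ with coefficients
symmetric in $i,j$. In both models, therefore, $\|u\|_\infty$ is non-increasing and
\begin{equation}\label{eq:energy}
\frac{\dd}{\dd t}\|u\|_2^2\le-c\,\mathcal E,\qquad
\mathcal E:=\frac1N\sum_{i<j}\frac{(u_i-u_j)^2}{(x_i-x_j)(\wt x_i-\wt x_j)}.
\end{equation}
Our aim is to prove that $N\|u(t_0/4)\|_2^2\to0$ in probability. For $z\in\C^+$, we
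set
\[
\Lambda_t(z):=\sum_i\big[\log(\lambda_i(t)-z)-\log(\wt\lambda_i(t)-z)\big],
\qquad\text{so that}\quad\partial_z\Lambda_t=-N(s_t-\wt s_t).
\]

\subsection{The initial time}

\begin{lemma}\label{lem:init}
For every compact $\mathcal K\subset\C\setminus S_{t_0}$, we have
$\sup_{\mathcal K\cap\C^+}|\Lambda_{t_0}|\to0$ in probability. With probability
tending to one, $\|u(t_0)\|_\infty\le CN^{-1/30}$.
\end{lemma}

\begin{proof}
Let $J$ be a union of disjoint closed intervals, one around each component of
$S_{t_0}$, that avoids $\mathcal K$ and, in Model B, the origin. Let $\chi$ be a
smooth function supported in $J$ and equal to one near $S_{t_0}$. Define
\[
F(z):=\sum_i\frac{\chi(\lambda_i(t_0))}{\lambda_i(t_0)-z}
-N\int\frac{\chi(x)}{x-z}\,\wh\rho_{t_0}(\dd x),\qquad z\in\Cs\setminus J,
\]
and define $\wt F$ in the same way. By Lemma~\ref{lem:prob}(ii), their second
moments under the reference laws are locally bounded in $z$. By Cauchy's formula
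and contiguity, their suprema over any compact set are tight.

With probability tending to one, both spectra are regular at time $t_0$, and then
$\Theta:=N(s_{t_0}-\wt s_{t_0})$ equals $F-\wt F$. By \eqref{eq:moments}, every
Laurent coefficient of $\Theta$ at infinity tends to zero in probability. Since
$\Cs\setminus J$ is connected, Vitali's theorem shows that $\Theta\to0$ locally
uniformly on this set, in probability. We have $\Theta(z)=O(z^{-2})$ and
$\Lambda_{t_0}(z)=\int_z^{z+\ii\infty}\Theta$, which proves the first claim.

Integrate $\Theta$ around a component of $J$. The result, divided by $2\pi\ii$, is
an integer that tends to zero. Hence, with probability tending to one, the two
spectra have the same number of points in each component. It follows that
$\lambda_i$ and $\wt\lambda_i$ lie within $N^{-1/5}$ of the same component of
$\wh S_{t_0}$.

Suppose that $\lambda_i<\wt\lambda_i$. The first spectrum has at least $i$ moving
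eigenvalues in $(-\infty,\lambda_i]$, and the second has fewer than $i$ in
$(-\infty,\wt\lambda_i)$. With $l=CN^{-1/20}$, the bound on the L\'evy distances
gives $\wh\rho_{t_0}((\lambda_i+l,\wt\lambda_i-l))\le2l$. By \eqref{eq:sqrt}, this
forces $\wt\lambda_i-\lambda_i\le Cl^{2/3}$. The other case is symmetric. In
Model B, the moving eigenvalues are bounded away from zero, so the same bound
holds for $u_i$.
\end{proof}

\subsection{Transport of the log-determinant}

From now on, let $\eta:=(\log N)^{-3}$, and define
\begin{equation}
\delta(t):=\int_{\wh S_t}\frac{|\Lambda_t(E+\ii\eta)|^2}{\sqrt{\kappa(E)+\eta}}\,\dd E.
\end{equation}

\begin{lemma}\label{lem:transport}
We have $\int_{t_0/2}^{t_0/4}\delta(t)\,\dd t\to0$ in probability.
\end{lemma}

\begin{proof}
Let $L_t(z)=\log\det(W_t-z)$, the sum of $\log(\lambda-z)$ over all $N$ eigenvalues.
It\^o's formula gives
\begin{equation}\label{eq:ito}
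\dd L_t(z)=\sum_i\varphi_z(x_i)\,\dd B_i
+\big[N\mathcal H(z,s_t(z))+\mathcal Bs_t(z)\big]\dd t,
\end{equation}
where
\begin{align*}
\varphi_z(x)&=\sqrt{\frac2{\beta N}}\,\frac1{x-z},&
\mathcal H(z,s)&=-\frac{s^2}2,&
\mathcal Bs&=\Big(\frac12-\frac1\beta\Big)\partial_zs&&\text{(A)},\\
\varphi_z(x)&=\frac1{\sqrt{\beta n}}\,\frac{2x}{x^2-z},&
\mathcal H(z,s)&=(1-\gamma_N)s-\gamma_Nzs^2,&
\mathcal Bs&=\gamma_N\Big(1-\frac2\beta\Big)\partial_z(zs)&&\text{(B)}.
\end{align*}
From \eqref{eq:Z} and \eqref{eq:m}, one checks in both models that the curve
$z_\tau=\wh Z_\tau(w)$ is a characteristic:
\begin{equation}\label{eq:char}
\dot z_\tau=\partial_s\mathcal H(z_\tau,\wh m_\tau(z_\tau)).
\end{equation}

Fix $t\in[t_0/2,t_0/4]$ and $E\in\wh S_t$, and take $w=\wh\omega_t(E+\ii\eta)$. This
point is bounded, and it is at distance at least $\epsilon$ from $K$ by
Lemma~\ref{lem:det}(i). Since $\wh Q_\tau$ increases with $\tau$, \eqref{eq:imZ}
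shows that $\im z_\tau\ge\eta$ for $\tau\in[t_0,t]$. Moreover, $t-t_0\ge|t_0|/2$, so
that
\[
\wh Q_{t_0}(w)\le(1-c)\wh Q_t(w)<1-c.
\]
Away from $I$, the functions $\wh Q_{t_0}$ and $\wh Z_{t_0}$ converge locally
uniformly to $Q_{t_0}$ and $Z_{t_0}$. Therefore $z_{t_0}$ lies in a compact set
$\mathcal K\subset\C\setminus S_{t_0}$ that does not depend on $N$, $t$ or $E$.

We evaluate \eqref{eq:ito} along $z_\tau$. As $\partial_zL_\tau=-Ns_\tau$ and
$\mathcal H$ is quadratic in $s$, \eqref{eq:char} shows that the drift equals
\[
\frac N2\,\partial_s^2\mathcal H\cdot(s_\tau-\wh m_\tau)^2
+\mathcal B(s_\tau-\wh m_\tau)
\]
plus a deterministic term, which is the same for the two processes. Subtracting,
we obtain
\begin{equation}\label{eq:transport}
\Lambda_t(E+\ii\eta)=\Lambda_{t_0}(z_{t_0})+M(t,E)+D(t,E)-\wt D(t,E).
\end{equation}
Here $D$ and $\wt D$ are the time integrals of the displayed expression for the
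two processes, and
\[
M(t,E)=\int_{t_0}^t\sum_i\big(\varphi_{z_\tau}(x_i)-\varphi_{z_\tau}(\wt x_i)\big)
\dd B_i.
\]

We treat the terms of \eqref{eq:transport} in turn. The first tends to zero
uniformly in $(t,E)$ by Lemma~\ref{lem:init}, and the weight $\kappa^{-1/2}$ is
integrable. By Lemma~\ref{lem:prob}(i) and Cauchy's estimate,
$\E|D|^2\le CN^{-2}\eta^{-24}$ under the reference law, and likewise for $\wt D$.
By Markov's inequality and contiguity, their weighted integrals over $(t,E)$ tend
to zero in probability.

Finally, $|\partial_x\varphi_{z_\tau}|\le CN^{-1/2}\eta^{-2}$ on $\R$. On the event
$\|u(t_0)\|_\infty\le CN^{-1/30}$, which is determined at time $t_0$, the same bound
holds for $u$ at all later times. On this event, the conditional second moment of
$M(t,E)$ is at most $CN^{-1/15}\eta^{-4}$. This completes the proof.
\end{proof}

\subsection{A Nash-type inequality}

\begin{lemma}\label{lem:nash}
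Let $t\in[t_0/2,t_0/4]$. If the first spectrum is regular at time $t$ and
$\|u(t)\|_\infty\le CN^{-1/30}$, then
\begin{equation}\label{eq:nash}
N\|u\|_2^2\le C\delta(t)+C\sqrt\eta\,N\mathcal E.
\end{equation}
\end{lemma}

\begin{proof}
Define the positive weights
\[
p_i(E):=\frac1{u_i}\int_{\wt\lambda_i}^{\lambda_i}
\frac{\eta\,\dd y}{(y-E)^2+\eta^2},\qquad p(E):=\sum_ip_i(E),
\]
by continuity if $u_i=0$. Then $\sum_ip_i(E)u_i=\im\Lambda_t(E+\ii\eta)$. Since
$(\lambda_i-\wt\lambda_i)/u_i\asymp1$ and $|\lambda_i-\wt\lambda_i|\le\eta$, we have
\[
p_i(E)\asymp\frac{\eta}{(\lambda_i-E)^2+\eta^2}.
\]
We draw three consequences. First, $\lambda_i$ is within $\eta$ of $\wh S_t$, so
$\int_{\wh S_t}p_i\,\dd E\ge c$. Second, by regularity and \eqref{eq:sqrt},
\[
p(E)\ge\frac c\eta\,\#\{i:|\lambda_i-E|\le\eta\}\ge cN\sqrt{\kappa(E)+\eta},
\qquad E\in\wh S_t.
\]
Third, by the semigroup property of the Poisson kernel,
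\[
\int_\R p_ip_j\,\dd E\le\frac{C\eta}{(\lambda_i-\lambda_j)^2+\eta^2}
\le\frac{C\eta}{(x_i-x_j)(\wt x_i-\wt x_j)}.
\]
We now integrate over $E\in\wh S_t$ the algebraic identity
\[
\sum_ip_iu_i^2=\frac1p\Big(\sum_ip_iu_i\Big)^2
+\frac1p\sum_{i<j}p_ip_j(u_i-u_j)^2.
\]
The left-hand side contributes at least $c\|u\|_2^2$. The first term on the right
contributes at most $C\delta(t)/N$. In the second term we use
$p\ge cN\sqrt\eta$, and obtain at most $C\sqrt\eta\,\mathcal E$.
\end{proof}

\subsection{Conclusion}

Let $y(t)=N\|u(t)\|_2^2$, which is non-increasing, and fix $\theta>0$. Let
$\mathcal T$ be the set of times in $[t_0/2,t_0/4]$ at which the first spectrum is
regular and $\delta(t)\le\theta$. By Lemma~\ref{lem:prob}(iii), Fubini's theorem,
contiguity and Lemma~\ref{lem:transport}, the measure of $\mathcal T$ is at least
$|t_0|/8$ with probability tending to one. By Lemma~\ref{lem:init}, we may also
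assume that $\|u\|_\infty\le CN^{-1/30}$ at all times. Then \eqref{eq:energy} and
\eqref{eq:nash} give
\[
y'(t)\le-c\,\eta^{-1/2}\big(y(t)-C\theta\big),\qquad t\in\mathcal T.
\]
Since $y(t_0)\le N^2$, it follows that
\[
y(t_0/4)\le C\theta+N^2\exp\big(-c(\log N)^{3/2}\big).
\]
As $\theta$ is arbitrary, $y(t_0/4)\to0$ in probability.

It remains to pass from time $t_0/4$ to time $0$. Given $x(t_0/4)$, the
configuration $x(0)$ consists of the eigenvalues (in Model B, the singular values)
of a Gaussian matrix whose mean is the diagonal matrix with entries $x_i(t_0/4)$.
The variances of its entries are of order $|t_0|/N$. The same is true for
$\wt x$, with the same covariance. The total variation distance between these two
Gaussian laws is at most $C\sqrt N\|u(t_0/4)\|_2$. Hence
\[
\TV(\mu_N\mathsf K,\wt\mu_N\mathsf K)
\le\E\min\big(1,C\,y(t_0/4)^{1/2}\big)\longrightarrow0.\qed
\]

\section{Proof of Theorem~\ref{thm:minimax}}\label{sec:minimax}

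\subsection{The lower bound}

Fix an interior point $x_0$ of $I$, and take $r>0$ small. Let $T_k$ be the
Chebyshev polynomial of degree $k=\lceil\log N\rceil$, and write
$\zeta=(w-x_0)/r$. Let the eigenvalues of $V$ be the $k$ solutions $w$ of
$T_k(\zeta)=1/2$, each repeated $q=\lfloor N/k\rfloor$ times, together with
$N-qk$ copies of $x_0$. Define $\wt V$ in the same way from $T_k(\zeta)=-1/2$.

The measures $\wh\nu_N$ converge to the arcsine law on $[x_0-r,x_0+r]$. For small
$r$, the disc $K=\{|w-x_0|\le2r\}$ is contained in $\{Q>1\}$, since $Q\ge c/r^2$
there. For $|\zeta|\ge2$, we have $|T_k(\zeta)|\ge3^k/2$, so that
\[
|h_N(w)|=q\,\Big|\log\frac{T_k(\zeta)+1/2}{T_k(\zeta)-1/2}\Big|
\le CN3^{-k}\longrightarrow0.
\]
Thus Assumption~\ref{ass} holds with $h=0$, and Corollary~\ref{cor:test} gives
$\TV(P_N,\wt P_N)\to0$.

Write $\zeta=\cos\phi$. Each of the $k$ intervals $j\pi/k<\phi<(j+1)\pi/k$
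contains one solution of each equation, and the two are at distance $\pi/(3k)$ in
$\phi$. The common atoms at $x_0$ do not affect $\mathcal W_1$. The monotone
matching is optimal, and hence
$\mathcal W_1(\wh\nu_N,\check\nu_N)\ge cr/k$.

Now conjugate $V$ and $\wt V$ by a Haar distributed matrix. As in the proof of
Corollary~\ref{cor:test}, the total variation distance between the two laws of the
observation equals $\TV(P_N,\wt P_N)$. By the triangle inequality, the maximal
risk of every estimator is at least
\[
\tfrac12\,\mathcal W_1(\wh\nu_N,\check\nu_N)\big(1-\TV(P_N,\wt P_N)\big)
\ge\frac c{\log N}.
\]

\subsection{The upper bound}

For a probability measure $\mu$ on $I$, let $\omega[\mu]$ and $m[\mu]$ be defined
by \eqref{eq:Z} and \eqref{eq:m} at $t=0$, with $(\mu,\gamma_N)$ in place of
$(\nu,\gamma)$. Fix $R$ so large that all these functions are analytic on
$|z|\ge R/2$, and that $\omega[\mu]$ maps the circle $|z|=R$ to a curve that winds
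once around $I$ at distance at least one. Let $\mathcal D$ be the unit disc
centered at $\ii R$. Our estimator is a measure $\mu$ that minimizes
$\|s_0-m[\mu]\|_{L^2(\mathcal D)}$ up to an error $1/N$. It can be chosen
measurably from a countable dense set.

Let $\Delta:=\|m[\mu]-m[\wh\nu_N]\|_{L^2(\mathcal D)}$. By Lemma~\ref{lem:prob}(i),
$\E\Delta\le C/N$ uniformly in $V$. The function $m[\mu]-m[\wh\nu_N]$ is bounded on
$|z|\ge R/2$, and it is at most $C\Delta$ on a smaller disc inside $\mathcal D$. By
the two-constants theorem, it is at most $C\Delta^b$ on $|z|=R$, for some fixed
$b\in(0,1)$.

On this circle, \eqref{eq:m} expresses $\omega[\mu]$ as a Lipschitz function of
$m[\mu]$, and \eqref{eq:Z} then does the same for $m_\mu(\omega[\mu])$. Consequently
$|m_\mu-m_{\wh\nu_N}|\le C\Delta^b$ on the image of the circle under
$\omega[\wh\nu_N]$. For a polynomial $p$ of degree $k$, Cauchy's formula and the
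Bernstein--Walsh inequality now give
\[
\Big|\int p\,\dd(\mu-\wh\nu_N)\Big|\le C^{k+1}\Delta^b\max_I|p|.
\]
By Jackson's theorem, every $1$-Lipschitz function on $I$ is within $C/k$ of a
polynomial of degree $k$. Therefore
\[
\E\,\mathcal W_1(\mu,\wh\nu_N)\le C/k+C^{k+1}N^{-b}.
\]
We conclude by taking $k=\lfloor c\log N\rfloor$ with $c$ small. \qed

\appendix

\section{Proof of Proposition~\ref{prop:gauss}}\label{app:gauss}

\subsection{The translation}

The convergence for $W_t$ is Lemma~\ref{lem:clt}. Since $\check\nu_N\to\nu$ (see
Appendix~\ref{app:lemmas}), the same lemma applies to $\wt W_t$, with the same
limit, if we center by $\check\rho_t$. By \eqref{eq:shift}, changing the centering
to $\wh\rho_t$ translates $\Xi(z)$ by $h(\omega_t(z))$.

\subsection{The Cameron--Martin norm}

The norm is the supremum of the ratio of the mean shift to the standard deviation,
over finite linear combinations of the $\xi_k$. We may equally use finite linear
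combinations of the values $\im\Xi(z)$, for $z\in\C^+$ with $|z|$ large. Indeed,
each family is approximated by the other, simultaneously in $L^2$ and in the
shift, through the series for $\Xi$ and its Fourier coefficients on a large circle.

Let $w_j=\omega_t(z_j)$, and let $g(w_1,w_2)=\log|(w_1-\overline{w_2})/(w_1-w_2)|$ be
the Green function of $\C^+$. By conformal invariance, the Green function of
$\Omega_t$ is $g_{\Omega_t}(w_1,w_2)=g(z_1,z_2)$. Since
$\Xi(\bar z)=\overline{\Xi(z)}$, formula \eqref{eq:cov} gives
\begin{equation}\label{eq:gff}
\Cov(\im\Xi(z_1),\im\Xi(z_2))
=\frac1\beta\big(g(w_1,w_2)-g_{\Omega_t}(w_1,w_2)\big).
\end{equation}
Equip $H_0^1(\C^+)$ with the squared norm $\frac\beta{2\pi}\int|\nabla U|^2$. The
orthogonal complement of $C_c^\infty(\Omega_t)$ consists of the functions that are
harmonic in $\Omega_t$. On this subspace, evaluation at $w_1\in\Omega_t$ is
represented by the right-hand side of \eqref{eq:gff}, with $g_{\Omega_t}$ extended
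by zero. This is the usual Markov decomposition of the Gaussian free field
\cite{Sheffield}.

It follows that the Cameron--Martin norm is the least norm of a function $U$ in this
subspace that equals $\im h$ for large $|w|$. Both $U$ and $\im h$ are harmonic on
the connected set $\Omega_t$, so they then agree on all of $\Omega_t$. Thus the norm
equals $\sd_t$.

To see that it is finite, let $U_0$ be $\im h$ multiplied by a smooth cutoff that
vanishes near $K$ and equals one outside the $\epsilon/2$-neighborhood of $K$. The
function $\im h$ vanishes on $\R\setminus K$ and $h(w)=O(1/|w|)$, so
$U_0\in H_0^1(\C^+)$. By Lemma~\ref{lem:det}(i), $U_0=\im h$ on $\Omega_t$ for every
$t\in[t_*,0]$.

\subsection{Continuity at $t=0$}

Let $U$ be the minimizer in \eqref{eq:d}. The function $\phi=U-U_0$ vanishes on
$\Omega$. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$, and set
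\[
\phi_\theta(x+\ii y):=\chi(y/\theta)\,\phi\big(x+\ii(1+\theta)y\big).
\]
By Hardy's inequality and the continuity of dilations, $\phi_\theta\to\phi$ in
$H_0^1(\C^+)$ as $\theta\downarrow0$. The function $Q(x+\ii y)$ is strictly decreasing
in $y>0$. Hence $\phi_\theta$ is supported in a compact subset of $\C^+$ on which
$Q>1$. For $t$ close to $0$, this set does not meet $\Omega_t$, so that
$U_0+\phi_\theta$ is admissible in the definition of $\sd_t$. Letting $t\uparrow0$
and then $\theta\downarrow0$, we obtain $\limsup_{t\uparrow0}\sd_t\le\sd$. \qed

\section{Proofs of the Lemmas in Section~\ref{sec:strategy}}\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
(i) Since $h_N$ is bounded near infinity, each moment of
$\check\nu_N-\wh\nu_N$ is $O(1/N)$. Thus $\check\nu_N\to\nu$. Replace $|w-v|^2$ by
$|w-v|^2+\theta$ in the definition of $Q_t$. The resulting function is jointly
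continuous in $w$, $t$, $\gamma$ and the measure, and it increases to $Q_t$ as
$\theta\downarrow0$. By compactness, for some $\theta>0$ it exceeds one on $K$ at
$t=0$. The claim follows from continuity.

(ii) Let $Z^\alpha$, $\omega^\alpha$ and $m^\alpha$ correspond to
$(1-\alpha)\wh\nu_N+\alpha\check\nu_N$ at time $t$. By \eqref{eq:Z},
\[
N\partial_\alpha Z^\alpha(w)=(1+t)h_N'(w)\quad\text{(A)},\qquad
N\partial_\alpha Z^\alpha(w)=\gamma_N(w+t)^2h_N'(w)\quad\text{(B)}.
\]
Since $\partial_\alpha\omega^\alpha
=-\partial_z\omega^\alpha\cdot(\partial_\alpha Z^\alpha)(\omega^\alpha)$, formula
\eqref{eq:m} gives, in both models,
\[
N\partial_\alpha m^\alpha(z)=-\partial_z\big[h_N(\omega^\alpha(z))\big].
\]
By (i), the point $\omega^\alpha(z)$ stays at distance $\epsilon$ from $K$, where
$h_N'$ is bounded. By \eqref{eq:imZ},
$|\partial_z\omega^\alpha|\le\im\omega^\alpha/\im z$. Integrating over $\alpha$ gives
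the first claim. Integrating also over $z$ from infinity gives \eqref{eq:shift}.

(iii) On each component of $\R\setminus I$, the function $Q_t$ is strictly convex.
It is at least $1+\epsilon$ near $I$ and tends to zero at infinity. Its minimum over
a bounded component is continuous and strictly increasing in $t$. After moving
$t_*$ closer to zero, we may assume that none of these minima equals one for
$t\in[t_*,0)$.

For $t\in[t_0,t_0/4]$, the equation $Q_t(x)=1$ therefore has a fixed number of real
solutions $e_j$, and $|Q_t'(e_j)|\ge c$. The same is true for $\wh Q_t$ and
$\check Q_t$, by locally uniform convergence away from $I$. The endpoints of the
support are the values $Z_t(e_j)$. These are nondegenerate local extrema of $Z_t$,
because $Z_t'=1-Q_t$ on $\R\setminus I$. This proves the statements on lengths, gaps
and convergence. Near these points $\check Z_t-\wh Z_t=O(1/N)$, which gives the
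statement on $\check S_t$.

For \eqref{eq:sqrt}, write $E=\wh Z_t(w)$ with $w=x+\ii y$ and $\wh Q_t(w)=1$. By
\eqref{eq:m}, $\wh\rho_t(E)\ge cy$. If $y$ is bounded below, there is nothing to
prove. If $y$ is small, then $\dist(x,I)\ge\epsilon/2$ by (i), and
\[
0\le\wh Q_t(x)-1=\wh Q_t(x)-\wh Q_t(w)\le Cy^2.
\]
By convexity and the bound on the slopes, $x$ is within $Cy^2$ of a solution
$\wh e_j$ of $\wh Q_t=1$. Since $\wh Z_t'(\wh e_j)=0$, we conclude that
$\kappa(E)\le|\wh Z_t(w)-\wh Z_t(\wh e_j)|\le Cy^2$.
\end{proof}

For Lemma~\ref{lem:prob} we use the following result of Bandeira, Boedihardjo and
van Handel \cite[Section~2]{BBvH}. Let $Y=A_0+\sum_kg_kA_k$ be a self-adjoint
$d\times d$ matrix, where the $g_k$ are independent standard Gaussian variables.
Let $Y_{\rm free}=A_0\otimes1+\sum_kA_k\otimes\mathsf s_k$, where the $\mathsf s_k$ are
free semicircular elements with trace $\tau$. Put $a^2=\|\E(Y-A_0)^2\|$, and let
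$b^2$ be the norm of the covariance matrix of the entries of $Y$. Then
\begin{equation}\label{eq:bbvh}
\big\|\E(Y-z)^{-1}-(\mathrm{id}\otimes\tau)(Y_{\rm free}-z)^{-1}\big\|
\le Ca^2b^2(\im z)^{-5}.
\end{equation}
Moreover, with probability at least $1-e^{-r^2}$, every eigenvalue of $Y$ is within
$C((ab)^{1/2}(\log d)^{3/4}+br)$ of the spectrum of $Y_{\rm free}$.

\begin{proof}[Proof of Lemma~\ref{lem:prob}]
We may assume that $V$ is diagonal. In Model A with $\beta=2$, take $Y=W_t$. In
Model A with $\beta=1$, write $W_t=Y+D$, where all the entries of $Y$ have variance
$(1+t)/N$ and $D$ is an independent centered diagonal Gaussian matrix. Then
$\|D\|\le N^{-1/3}$ with probability $1-o(1)$. By the resolvent expansion to second
order, $D$ changes $\E s_t(z)$ by $O(N^{-1}(\im z)^{-3})$. In Model B, let $Y$ be the
self-adjoint dilation of $n^{-1/2}(V+t)^{1/2}X$, and use the spectral parameter
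$\sqrt z$.

In each case $a\le C$ and $b\le CN^{-1/2}$. The Dyson equation for $Y_{\rm free}$ has
a diagonal solution. It reduces to the equation of Pastur in Model A and to that of
Marchenko and Pastur in Model B, and these are solved by $\wh m_t$. Hence
\eqref{eq:bbvh} gives
\begin{equation}\label{eq:mean}
|\E s_t(z)-\wh m_t(z)|\le CN^{-1}(\im z)^{-6}.
\end{equation}
No assumption on $V$ other than a bound on its spectrum has been used. For
$\wt W_t$, the same bound follows with the help of Lemma~\ref{lem:det}(ii).

As a function of the underlying standard Gaussian variables, $s_t(z)$ is Lipschitz
with constant $CN^{-1}(\im z)^{-3}$. Gaussian concentration and \eqref{eq:mean} give
(i). Similarly, $\Tr\psi(W_t)$ is Lipschitz with constant $C\|\psi\|_{C^1}$, which
bounds its variance. Its mean is controlled by \eqref{eq:mean} and the
Helffer--Sj\"ostrand formula. This gives (ii).

For (iii), the quoted result with $r=\log N$ confines the moving eigenvalues to
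within $CN^{-1/4}\log N$ of $\wh S_t$. In Model B we also use that the nonzero
singular values of $n^{-1/2}X$ are bounded away from zero with probability $1-o(1)$,
as $\gamma\ne1$. For $\wt W_t$ we use in addition Lemma~\ref{lem:det}(iii). Finally,
apply (ii) to $O(N^{1/20})$ smoothed step functions of width $N^{-1/20}$, placed on a
grid of the same mesh. Their $C^8$ norms are $O(N^{2/5})$. By Chebyshev's inequality
and a union bound, all these statistics deviate by less than $N^{19/20}$ with
probability $1-o(1)$. This bounds the L\'evy distance.
\end{proof}

\end{document}
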